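# Extended states for band matrices of fixed width and for the Gaussian Anderson model in dimensions $d\ge3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Gaussian random band matrix on $\mathbb Z^d$, $d\ge3$, with a large but fixed band width has purely absolutely continuous spectrum in the bulk. We prove the same for the weakly disordered Gaussian Anderson model, on any compact interval inside the free band that avoids its centre. The proof reveals the potential gradually and represents its unrevealed part by absorbers. The scattering probabilities between the absorbers form an electrical network, whose effective resistances evolve almost deterministically.

## 1. Results

Bourgade, Erdős, Yau and Yin [1] proved universality for band matrices whose width is comparable to their size. The question behind their work is whether a disordered system with finite-range hopping has extended states. For band matrices in $d\ge3$, the conjecture is that a fixed large width suffices, whatever the volume (see [4, §1]).

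Fix $d\ge3$, and write $|x|$ for the sup norm. We consider two operators on $\ell^2(\mathbb Z^d)$. Both are almost surely essentially self-adjoint on finitely supported functions.

* **Band model.** Put $M=(2W+1)^d$. The matrix $H$ is real symmetric. Its entries with $|x-y|\le W$ are independent $N(0,1/M)$ variables, up to symmetry, and the others vanish.
* **Anderson model.** $H=\Delta+V$, where $\Delta$ is the adjacency operator and the $V_x$ are independent $N(0,\lambda^2)$.

**Theorem 1.** *For every compact interval $I\subset(-2,2)$ there is $W_0$ with the following property. For each fixed $W\ge W_0$, almost surely the spectrum of the band model contains $I$ and is purely absolutely continuous in $I$.*

**Theorem 2.** *For every compact interval $I\subset(-2d,2d)\setminus\{0\}$ there is $\lambda_0>0$ such that the same holds for the Anderson model whenever $0<\lambda\le\lambda_0$.*

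Both follow from a local law with no lower bound on the spectral scale. For the band model put $s_0=1/M$ and $m(E)=(-E+i\sqrt{4-E^2})/2$. For the Anderson model put $s_0=\lambda^2$ and $m(E)=(\Delta-E-i0)^{-1}_{00}$. We show that, for some $\gamma>0$, every $E\in I$ and all sufficiently small $\eta>0$,
$$\mathbb P\big(|(H-E-i\eta)^{-1}_{00}-m(E)|\le 2s_0^{\gamma/3}\big)\ge1-s_0. \tag{1.1}$$

**Previous results.** In one dimension the transition at $W\approx\sqrt N$ was established by Yau–Yin, Erdős–Riabov and Drogin [2]. Poisson statistics and the critical crossover were obtained by Fan–Zou and Ghosal–Remy [3].

In $d\ge3$ the strongest result I know is that of Dubova, Yang, Yau and Yin [4]. They prove delocalization and universality for complex Gaussian block band matrices in volumes $N\le W^{C}$. Theorem 1 gives delocalization in infinite volume at fixed $W$.

For the Gaussian Anderson model, Black, Drogin and Hernández [5] reached spectral scales $\lambda^{2+\kappa_d}$. In October 2026 OpenAI announced purely absolutely continuous spectrum for a weakly disordered Anderson model in $d\ge3$, on a certain open interval $I_d$ [6]. I know that preprint only through the account cited in [6], and do not use it. I claim no priority for the existence of some absolutely continuous spectrum in the Anderson model. The point of Theorem 2 is that $I$ is arbitrary.

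We do not treat non-Gaussian entries, eigenvalue statistics at fixed $W$, or the centre of the Anderson band.

**Sources of ideas.** The flow is a variant of the characteristic flow used in [7, 2, 4]. Fictitious absorbing leads go back to Büttiker [8]. The bookkeeping follows multiscale analysis [9], and $\ell^p$ resolvent bounds appear in [5]. The last step follows Simon–Wolff and Jakšić–Last [10]. The main new ingredients are the resistance estimate in §3 and the removal of rare bad regions in §5.5.

## 2. Probes and their network

**Conventions.** We work with a small variance $s\le s_0$ and put
$$L=s^{-1000},\qquad \delta=s^\gamma,\qquad s'=s^A,\qquad \omega=e^{(\log L)^{3/4}},\qquad p=\tfrac{2d}{d-2}.$$
Here $\gamma\le 1/40$ is fixed and $A$ is a large constant. Constants may depend on $d,I,\gamma,A$, but not on $s,E,\eta$. We take $s_0$ small and suppress integer parts.

"Polynomial" means at most $L^C$. We write $a\prec b$ for $a\le(\log L)^Cb$. "W.o.p." means with probability at least $1-L^{-D}$ for every fixed $D$, once $L$ is large. All matrices below have polynomial size.

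We use two standard facts.

**(M)** Let $\mathcal M$ be a continuous matrix martingale started at $0$, and let $\varsigma$ be deterministic. W.o.p., $\|\mathcal M_t\|\prec\varsigma$ at all times at which $\int d\mathcal M\,d\mathcal M^*$ and $\int d\mathcal M^*d\mathcal M$ have norm at most $\varsigma^2$. This is the matrix Freedman inequality [11]. We apply it on unit time intervals. We call the derivative of the quadratic variation the *noise rate*.

**(I)** Let $q=\sqrt{\log L}$. Suppose a matrix has norm $O(1)$ on $\ell^\infty$ and at most $L^{-c}$ on $\ell^2$. By interpolation its norm on $\ell^q$ is $o(1/\log L)$. Passing between the $\ell^q$ and $\ell^\infty$ norms of a vector costs less than $\omega^{1/10}$.

**States.** In both models $H=H_0+V$, where $V$ is the diagonal part. Write $V_x=\mathcal B_x(s_0)$ with independent Brownian motions $\mathcal B_x$. A *state* is a complex potential $z$ in which each site is of one of two kinds:

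* *closed*: $z_x=V_x$;
* a *probe* of variance $\sigma_x>0$ and parameter $m_x\in\mathbb C_+$: $z_x=\mathcal B_x(s_0-\sigma_x)-\sigma_xm_x$.

A probe has absorption $\alpha_x=\sigma_x\operatorname{Im}m_x$. On a box $\Lambda$ let
$$G=G_\Lambda=(H_0+z-E-i\eta)^{-1},\qquad \eta>0 .$$
This matrix is symmetric.

Let $J$ be the matrix with a row $\sqrt{\alpha_x}e_x^T$ for each probe and a *background* row $\sqrt\eta\,e_u^T$ for each site. Its rows are called *channels*. Since $G-G^*=2iG^*J^*JG$, the matrix $S=1+2iJGJ^*$ is unitary, and
$$\|JGe_x\|^2=\operatorname{Im}G_{xx},\qquad \|JGJ^*\|\le1,\qquad S^*JGe_x=\overline{JGe_x}. \tag{2.1}$$

For a set $X$ of probes define, on $X$,
$$T=\operatorname{diag}(\alpha_x\operatorname{Im}G_{xx}),\qquad \mathsf C_{xy}=\alpha_x\alpha_y|G_{xy}|^2,$$
$$\mathcal L=T-\mathsf C,\qquad\Gamma=\mathcal L^{-1},\qquad P_x(y)=\mathsf C_{xy}/T_x.$$
Extend a real function $f$ on $X$ by zero to all other channels, which we call the *ground*. Then
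$$\mathcal E(f):=\langle f,\mathcal Lf\rangle=\tfrac18\|[S,f]\|_{\rm HS}^2=\tfrac12\sum_{x,y}\mathsf C_{xy}(f_x-f_y)^2+\sum_xk_xf_x^2, \tag{2.2}$$
where $k_x>0$ is the conductance from $x$ to the ground. The spectrum of $T^{-1/2}\mathsf CT^{-1/2}$ lies in $(-1,1)$, so
$$\Gamma\ge T^{-1}+T^{-1}\mathsf CT^{-1},\qquad\Gamma\ge\tfrac12T^{-1}. \tag{2.3}$$
The local energies $\mathcal E_w(f)=\|(f-f_w)JGe_w\|^2$ satisfy $\sum_{w\in X}\alpha_w\mathcal E_w(f)\le2\mathcal E(f)$.

## 3. The flow

Fix a state on $\Lambda$. Let $X$ be a set of probes of variance $s$, with parameters in a fixed compact subset of $\mathbb C_+$, and let $Y\subset X$. Assume that the unused increments of the $\mathcal B_x$, $x\in X$, are independent of these data. Probes outside $X$ stay frozen.

Put $\sigma=se^{-t}$, and define $t_1$ by $\sigma(t_1)=s'$. The active set $\mathcal A$ is $X$ until time $t_1$ and $X\setminus Y$ afterwards. An active probe has variance $\sigma$, and its parameter obeys
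$$\dot m_x=\varepsilon_x:=G_{xx}-m_x .$$
At $t=\infty$ the sites of $X\setminus Y$ are closed, and those of $Y$ are probes of variance $s'$.

Let $\chi=2\operatorname{diag}(\varepsilon)1_{\mathcal A}$. For active $w$ we have $dz_w=\sqrt\sigma\,d\beta_w+\sigma(G_{ww}-\chi_w)dt$, with standard Brownian motions $\beta_w$. Itô's formula gives
$$dG=-\sqrt\sigma\sum_{w\in\mathcal A}Ge_we_w^TG\,d\beta_w+\sigma G\chi G\,dt. \tag{3.1}$$
In this section indices range over $X$, and $\|G\|$ is the norm of the $X\times X$ block. We write $\mathcal E^0$ for the form at time $0$.

**Proposition 3.** *Let $K\ge1/s$ be polynomial, and put $\nu(t)=\min(\delta,K\sigma^{1/3})$. Assume that at time $0$:*

* **(H1)** $|G_{xx}-m_x|\le\delta$ *and* $|G_{xy}|\lesssim1$;
* **(H2)** $\|(sG_{xy}^2)\|\le\delta$;
* **(H3)** $\langle P_x,\Gamma P_x\rangle\le\delta^2$;
* **(H4)** $s^2\sum_{|G_{xy}|>\delta}(f_x-f_y)^2\le\delta\,\mathcal E^0(f)$;
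* **(H5)** $\|f\|_p^2\le K\mathcal E^0(f)$.

*Then w.o.p. each $m_x$ and $G_{xy}$ changes by at most $\delta^{1/3}$ up to time $t_1$.*

*Assume in addition, with $\Upsilon\ge1/s'$ polynomial, that*

* **(H6)** $\|f\|_2^2\le\Upsilon\big(\mathcal E^0(f)+s'\sum_Yf^2\big)$.

*Fix a time $u\lesssim\log L$ and a set $F$ of at most $n$ frozen probes, $n\ge1$. Then w.o.p. the following hold at $t=\infty$.*

* **(a)** $|G_{xy}-G_{xy}(u)|\le\omega^2\nu(u)^{1/2}$ *and* $\|1_FJ(G-G(u))e_x\|\le\omega^2(n\nu(u))^{1/4}$.
* **(b)** $\max_Y|G_{yy}-m_y|+\|(s'G_{xy}^2)_{x,y\in Y}\|\le2\nu(t_1)^{1/5}$.
* **(c)** *For each $f$ on $Y$ there is $g$ on $X$ with* $\mathcal E^0(g)+s'\sum_Y(f-g)^2\lesssim\mathcal E(f)$.
* **(d)** $\|G\|\lesssim\Upsilon\delta^{-3}$.

**Proof.** Let $t_*=C_*\log L$ with $C_*$ large. Define
$$v_x=\sigma\sum_y|G_{xy}|^4,\qquad v=\max_x v_x,\qquad \hat v=\max_x\sum_y\sigma_y|G_{xy}|^4,\qquad Q_{xy}=\sqrt{\sigma_x\sigma_y}\,G_{xy}^2,$$
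$$\hat\nu(t)=\nu(t\wedge t_1),\qquad \bar T_x=\sigma_x(\operatorname{Im}m_x(0))^2,\qquad\bar\Gamma=\Gamma(0)+\bar T^{-1}-\bar T(0)^{-1}.$$
Stop at $t_*$, or earlier if one of the following bounds is saturated:
$$\begin{gathered}v\le\omega\nu,\qquad\|\chi\|\le\omega\nu^{1/2},\qquad\max|G_{xy}-G_{xy}(0)|\le\omega^2\delta^{1/2},\\ \|Q\|\le\hat\nu^{1/5},\qquad\Gamma\le(1+\delta^{1/5})\bar\Gamma.\end{gathered} \tag{3.2}$$
They hold strictly at time $0$, since (H3) and (2.3) give $v(0)\lesssim\delta^2$. We show that w.o.p. each of them improves. Note that $e^{t/3}\nu(t)$ is nondecreasing.

Under (3.2) we have $\alpha_x\asymp\sigma_x\ge\sigma$ and $T=(1+O(\omega^2\delta^{1/2}))\bar T$. By (2.1), for every row $h$ of $\sigma G\chi G$,
$$\sum_y\sigma_y|G_{xy}|^2\lesssim1,\qquad\|\sigma G\|\lesssim1,\qquad \|h\|_\infty^2+\sum_y\sigma_y|h_y|^2\lesssim\|\chi\|^2 . \tag{3.3}$$
For a channel vector $h$, let $b=GJ^*h$ or $b=G^*J^*h$. Then (2.1) gives $\|b\|_\infty^2+\sum\sigma_y|b_y|^2\lesssim\|h\|^2$. By Cauchy–Schwarz,
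$$\sum_y\sigma_y|G_{yw}|^2|b_y|^2\lesssim\hat v^{1/2}\|h\|^2. \tag{3.4}$$

*Step 1: entries.* The entry $G_{xy}$ has drift $O(\|\chi\|)$ and noise rate at most $v$. So its change after any fixed time $u$ is $\prec\omega\nu(u)^{1/2}$. This improves the third bound in (3.2). Taking $u=t_1$ and using (3.3) also gives $\hat v\lesssim\omega^4\hat\nu$.

Put $\phi_w=\|1_FJGe_w\|^2$. By (2.1), $\phi_w\lesssim1$ and $\sigma\sum\phi_w\lesssim n$. The vector $1_FJGe_x$ has drift $O(\|\chi\|)$ and noise rate at most $\sigma\sum_w|G_{xw}|^2\phi_w\lesssim(nv)^{1/2}$. This proves (a), with room to spare, up to the stopping time.

*Step 2: the network.* First consider the part $\sqrt\sigma d\beta_w+\sigma G_{ww}dt$ of $dz_w$. Under it $G$ has no drift, $\dot\alpha_w=-\sigma\operatorname{Im}G_{ww}$, and $|G_{xy}|^2$ has drift $\sigma\sum_{\mathcal A}|G_{xw}|^2|G_{wy}|^2$. With $U=\sigma1_{\mathcal A}/\alpha^2$, the resulting drift of $\mathcal L$ is
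$$-TUT+TU\mathsf C+\mathsf CUT-\mathsf CU\mathsf C=-\mathcal LU\mathcal L .$$

The remaining part $-\sigma\chi_wdt$ changes $S$ at the rate
$$\tfrac12\rho(S-1)+\tfrac12(S-1)\rho+\tfrac i2(S-1)\tilde\rho(S-1).$$
Here $\rho=\dot\alpha/\alpha$ and $\tilde\rho=\dot z/\alpha$ are diagonal, of norm $O(\|\chi\|)$. By (2.2) and the Leibniz rule for commutators, this changes $\mathcal E(f)$ at the rate $O(\|\chi\|)\mathcal E(f)$.

Writing $a_w=JGe_w$, we obtain
$$d\mathcal L=(-\mathcal LU\mathcal L+\mathcal R)dt+\sqrt\sigma\sum_{\mathcal A}N_wd\beta_w,\qquad N_wf=-\operatorname{Im}\big[a_w\cdot S^*(fa_w)\big],$$
where $\pm\mathcal R\lesssim\|\chi\|\mathcal L$ and the dot is the entrywise product. Hence
$$d\Gamma=U\,dt-\Gamma\mathcal R\Gamma\,dt+\sigma\sum_w\Gamma N_w\Gamma N_w\Gamma\,dt-\sqrt\sigma\sum_w\Gamma N_w\Gamma\,d\beta_w. \tag{3.5}$$

We need two properties of $\bar\Gamma$. For $|x|<1$ we have $\frac1{1-x}\le1+\delta+\frac3\delta\frac{x^2}{1-x}$. At time $0$ this gives
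$$\Gamma\le(1+\delta)T^{-1}+\tfrac3\delta\, T^{-1}\mathsf C\Gamma\mathsf CT^{-1}.$$
The matrix $T^{-1}\mathsf C\Gamma\mathsf CT^{-1}$ is positive semidefinite, with diagonal at most $\delta^2$ by (H3). Using (H5) as well, with $p^*$ the conjugate exponent, we get at all times
$$\langle j,\bar\Gamma j\rangle\le(1+\delta^{1/3})\langle j,T^{-1}j\rangle+\min\big(3\delta\|j\|_1^2,\ K\|j\|_{p^*}^2\big). \tag{3.6}$$
Next, given $f$, put $g=\Gamma(0)\bar\Gamma^{-1}f$. Then
$$\mathcal E^0(g)+\sum_x\bar T_x(f-g)_x^2\le\langle f,\bar\Gamma^{-1}f\rangle\le(1+\delta^{1/5})\mathcal E(f). \tag{3.7}$$

We claim that
$$\sigma\sum_wN_w\Gamma N_w\le\kappa\,\Gamma^{-1},\qquad\kappa=C\omega^2\delta^{1/2}. \tag{3.8}$$
Since $S^*a_w=\bar a_w$, we have $j:=N_wf=-\operatorname{Im}[a_w\cdot S^*h]$ with $h=(f-f_w)a_w$. Thus $\|j\|_1^2\lesssim\mathcal E_w(f)$. Expanding $S^*=1-2iJG^*J^*$ and using (3.4),
$$\sum_y\frac{j_y^2}{\sigma_y}\lesssim\hat v^{1/2}\mathcal E_w(f)+\sum_y\sigma_y|G_{yw}|^4(f_y-f_w)^2 .$$
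Multiply by $\sigma$ and sum over $w$. In the last sum, pairs with $|G_{yw}(0)|\le\omega^2\delta^{1/2}$ contribute $O(\omega^4\delta)\mathcal E(f)$.

For the other pairs $|G_{yw}|\le2|G_{yw}(0)|$, and we split $f=g+(f-g)$. The part $g$ contributes $O(\delta)\mathcal E^0(g)$ by (H4). The part $f-g$ contributes $O(v(0))\sum\sigma_y(f-g)_y^2$. Now (3.6) and (3.7) give (3.8).

Fix an integer $i$, and conjugate the martingale in (3.5) by $\bar\Gamma(i)^{-1/2}$. Since $\Gamma\le2\bar\Gamma(i)$ for $t\le i$, (3.8) bounds its noise rate by $4\kappa$. Moreover $\bar\Gamma$ grows by at most a bounded factor per unit time.

So, after integration, the last three terms of (3.5) are $\prec(\sqrt\kappa+\omega\delta^{1/2})\bar\Gamma(t)$. Also
$$\int_0^tU=(1+O(\omega^2\delta^{1/2}))(\bar T^{-1}-\bar T(0)^{-1}).$$
This improves the last bound in (3.2).

*Step 3: fourth moments.* Let $j_y=\sigma|G_{xy}|^2$. Then $\|j\|_1\lesssim1$ and $\|j\|_{p^*}^2\lesssim\sigma^{2/p}\le\sigma^{1/3}$. Apply (2.3), (3.2) and (3.6) to the vector $(j_y\operatorname{Im}G_{yy})_y$. The leading terms cancel, leaving
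$$\sum_{w,y}j_w|G_{wy}|^2j_y\lesssim\delta^{1/5}v_x+\nu. \tag{3.9}$$
Up to a constant, the left side bounds the Itô term in $dv_x$. By (3.3) and Hölder's inequality, the drift in (3.1) contributes $O(v^{3/4}\|\chi\|)\ll\nu$. Hence
$$dv_x\le(-\tfrac12v_x+C\nu)dt+d\mathcal M_x .$$

To bound the noise, use the norms $\|h\|_{(r)}=(\sigma\sum|h_y|^r)^{1/r}$. The noise rate is $\lesssim v^{1/2}\|\sigma Gh\|_{(4)}^2$, where $h_y=|G_{xy}|^2\bar G_{xy}$. Split $h=h_1+h_2$, with $h_1$ the part where $|G_{xy}|>v^{1/3}$. Then
$$\|\sigma Gh_1\|_{(4)}\le v^{1/4}\|h_1\|_{(1)}\le v^{11/12},\qquad\|\sigma Gh_2\|_{(2)}\lesssim v^{5/6},\qquad\|\sigma Gh_2\|_\infty\le v.$$
So the noise rate is $O(v^{7/3})$, and $v\lesssim\nu$.

*Step 4: $Q$ and $\varepsilon$.* By (3.1), (3.3) and Schur's test,
$$dQ=\big(-\tfrac12(1_{\mathcal A}Q+Q1_{\mathcal A})+Q1_{\mathcal A}Q+O(\|\chi\|)\big)dt+d\mathcal M .$$
The coefficient of $d\beta_w$ has entries $-2\sqrt{\sigma\sigma_x\sigma_y}\,G_{xw}G_{xy}G_{wy}$. By (3.4), the noise rate tested on a unit vector $f$ is
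$$\lesssim\hat v^{1/2}\sigma\sum_{w,y}|G_{wy}f_y|^2\lesssim\hat v^{1/2}.$$
The linear term damps $Q$ before $t_1$ and is contractive afterwards. Therefore $\|Q\|\prec\omega\hat\nu^{1/4}$.

On $\mathcal A$ we have $d\varepsilon=(2Q1_{\mathcal A}-1)\varepsilon\,dt+d\mathcal M$, with noise rate at most $v$ in each coordinate. Duhamel's formula in $\ell^q$ and (I) give $\|\chi\|\prec\omega^{3/5}\nu^{1/2}$.

Thus (3.2) holds w.o.p. up to $t_*$. This proves the first assertion.

*Step 5: the norm.* Assume (H6) and $\sigma\le\delta/\Upsilon$. For $f$ supported on $\mathcal A$, (3.7) gives
$$(1+\delta^{1/5})\mathcal E(f)\ge\sum_{\mathcal A}\big(cg^2/\Upsilon+\bar T(f-g)^2\big)\ge(1-C\delta)\sum_{\mathcal A}\bar Tf^2 .$$
So the nonnegative matrix $(\sigma|G_{xy}|^2)_{x,y\in\mathcal A}$ has norm $O(\delta^{1/5})$.

For $x\in\mathcal A$, the quantity $\mu_x=\sigma\sum_y|G_{xy}|^2$ satisfies
$$d\mu_x=\Big(-\mu_x+\sum_{w\in\mathcal A}\sigma|G_{xw}|^2\mu_w+O(\|\chi\|)\Big)dt+d\mathcal M_x,$$
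with noise rate $O(\hat v^{1/2})$ by (3.4). By (I), $\max\mu\le\delta^{1/5}$ from the time at which $\sigma=\delta^3/\Upsilon$.

At that time $\|G\|\lesssim\Upsilon\delta^{-3}$. Afterwards the matrix $G$ has drift $O(\|\chi\|\|G\|)$ and noise rate at most $\delta^{1/5}\|G\|^2$. So this bound does not double before $t_*$.

Finally, $z$ changes by $\prec\sigma(t_*)^{1/2}$ between $t_*$ and $\infty$. Since $\|G\|$ is polynomial, the quantities in (a)–(d) change by an arbitrarily high negative power of $L$ when $C_*$ is large. Now (a), (b) and (d) follow. So does (c), from (3.7), because (3.7) and (H5) bound $\|f\|_2^2$ by a polynomial times $\mathcal E(f)$. ∎

## 4. The multiscale construction

Let $s_{k+1}=s_k^A$. At stage $k$ we write $s=s_k$, and primes refer to stage $k+1$.

Put $a_1=5d+5$. Choose $a_2,\dots,a_6$ successively, each large in terms of $d$ and its predecessors. Set
$$R=L^{a_1},\quad r=L^{a_2},\quad K=L^{a_4},\quad\tau=L^{-a_5},\quad\bar R=L^{a_6}.$$
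Then choose $A$ so large that $\bar R^{2d}\le(s')^{-1/1000}$, and put $D=4dA(a_6+1)$.

Tile $\mathbb Z^d$ by *cells* of side $r$. An edge between probes is *strong* if $\mathsf C_{xy}\ge L^{-a_3}$. A probe is *leaky* if its conductance to the background channels is at least $L^{-a_3}$. We write $B(x,\rho)$ for the sup-norm ball.

**Definition.** Consider a state whose probes all have variance $s$. A point $o$ is *good* if (G1) holds and, when $o$ is a probe, (G2)–(G5) hold too. In (G2)–(G5) we use $G=G_{B(o,\bar R)}$ and the network of all probes in that box.

* **(G1)** $|G_{B(u,R)}(u,w)|\le e^{-L}$ whenever $u\in B(o,\bar R)$ and $|u-w|\ge R/2$.
* **(G2)** $|G_{oo}-m_o|\le\delta^2$, and the matrix $(sG_{xy}^2)$ on the probes of $B(o,2R)$ has norm at most $\delta^2$.
* **(G3)** $\langle P_o,(\mathcal L+\tau)^{-1}P_o\rangle\le\delta^3$.
* **(G4)** For each cell adjacent to that of $o$, a path of strong edges in $B(o,r^2)$ joins $o$ to a probe of that cell or to a leaky probe.
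* **(G5)** $|G_{oy}|\le\delta^2$ for all probes $y\ne o$.

Other points are *bad*.

At stage $0$ every site is a probe of variance $s_0$ and parameter $m(E)$. Stage $k+1$ is obtained from stage $k$ by four rules.

1. **Candidates.** Give the sites fresh independent uniform labels, except that the origin gets the smallest label. For each $u\in L'\mathbb Z^d$ with no bad point in $B(u,L'/3)$, the *candidate* is the probe of smallest label in the cell of $u$, if there is one.

2. **Parameters.** For each candidate $y$, run the flow of §3 in $B(y,L'/4)$ until $t_1$. Take for $X$ the probes farther than $\bar R$ from the boundary of that box. If $m_y$ changes by at most $\delta^{1/3}$, *retain* $y$, with variance $s'$ and the resulting parameter.

3. **Closing.** Close all other good probes, and call the resulting state $z^\flat$. The bad probes are unchanged in $z^\flat$. Close them too to obtain $z^\sharp$.

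4. **Cleaning.** Let $\ell=(L')^{5d+3}$. Perform $(s')^{-6}$ rounds. In each round close, in both states, every remaining retained probe $y$ with
$$\mathfrak d_y:=\|J^\sharp(G^\sharp-G^\flat)e_y\|>(s')^2,$$
computed in $B(y,\ell)$. The final $z^\sharp$ is the state of stage $k+1$.

Each decision to reveal more of a Brownian path uses only data already revealed. So, given the revealed data, the unused increments at the probes remain independent Brownian motions.

By induction, the state at a site depends only on randomness within distance $R$. Hence goodness depends only on randomness within distance $2\bar R$. All parameters stay within $2s_0^{\gamma/3}$ of $m(E)$.

**Proposition 4.** *Suppose that at stage $k$ every point is bad with probability at most $L^{-D}$. Then at stage $k+1$ every point is bad with probability at most $(L')^{-D}$. The probability that the origin is a probe at stage $k$ but not at stage $k+1$ is at most $2L^{-D/2}$.*

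Condition (G5) is used only to obtain (H4) and the bound $|G_{xy}|\lesssim1$. For the Anderson model we omit (G5) at stage $0$ and check these two facts directly.

## 5. Proof of Proposition 4

Fix $o$ and let $\Lambda=B(o,L'\bar R')$, so that $|\Lambda|\le L^{D/2}$. Multiples of $\Lambda$ denote concentric boxes.

### 5.1. Exceptional events

By independence, the probability that $\Lambda$ contains $2A+1$ bad points at mutual distances above $5\bar R$ is at most $L^{-D/2}(L')^{-D}$. We discard this event. Then $\Lambda$ contains at most $n:=\bar R^{2d}$ bad points.

W.o.p. all entries of $H$ and all Brownian paths in $\Lambda$ are bounded by $L$. Wegner's estimate [12] states that
$$\mathbb P(\operatorname{dist}(E,\operatorname{spec}H_B)\le\epsilon)\lesssim s_0^{-1/2}|B|\epsilon .$$
So w.o.p. this distance exceeds $e^{-\sqrt L}$ for all boxes $B\subset\Lambda$. It follows that
$$\|G_B\|\le e^{3\sqrt L} \tag{5.1}$$
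for every state whose probes have bounded parameters and inverse-polynomial absorption.

Indeed, suppose a unit vector $\psi$ has $\|G_B^{-1}\psi\|<e^{-3\sqrt L}$. Taking imaginary parts gives $\|J\psi\|^2<e^{-3\sqrt L}$. Then $\|(H_B-E)\psi\|<e^{-\sqrt L}$, a contradiction.

We work on these events but never condition on them. The hypotheses of Proposition 3 concern only stage-$k$ data and labels. We apply that proposition conditionally on those data whenever its hypotheses hold.

### 5.2. Locality

Call a quantity *negligible* if it is at most $e^{-L+C\sqrt L}$. Call $u$ *$\rho$-screened* if, in some box containing $B(u,\rho)$, $G(u,w)$ is negligible for $|u-w|\ge\rho/2$. We always have $\rho\ge R$, which far exceeds the range of $H_0$.

**Lemma 5.**

1. *If $u$ is $\rho$-screened, then $Ge_u$ changes negligibly when the box or the state is altered outside $B(u,\rho)$.*
2. *If all $w$ with $\rho_1<|w-u|\le\rho_1+L$ are $\rho$-screened, then $u$ is $2(\rho_1+\rho)$-screened.*
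3. *Let $X$ consist of $R$-screened points at distance above $R$ from the boundary, with $|G_{xy}|\lesssim1$ on $X$. Add a potential $Z$ on $X$ with $\|Z\|\le1$. Suppose the new resolvent $\tilde G$ has polynomial norm at most $\Xi\ge1$ on $X$. Then $\tilde G(u,w)$ is negligible if $u$ was $R$-screened, is at distance above $R$ from the boundary, and $|u-w|\ge\Xi\bar R$.*

**Proof.** (1) The truncation of $Ge_u$ to $B(u,\rho/2)$ solves the new resolvent equation up to a negligible error. Apply (5.1).

(2) Use the resolvent identity between $B(u,\rho_1)$ and the larger box, together with (5.1).

(3) On $X$ we have $\tilde G=(1+GZ)^{-1}G$, and $(1+GZ)^{-1}=1-\tilde GZ$ has norm at most $2\Xi$. Truncate $G$ to range $R$. Conjugation by $e^{a|\cdot-x|}$ changes the truncated matrix by $O(aR^{d+1})$.

A Neumann series with $a=c/(\Xi R^{d+1})$ now shows that $\tilde G_{xy}$ is negligible for $x,y\in X$ with $|x-y|\ge\Xi\bar R/2$. Finally use $\tilde G=G-G(Z-Z\tilde GZ)G$ on the whole box. ∎

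### 5.3. The hypotheses of Proposition 3

Let $X$ be the set of good probes of $\Lambda$ farther than $\bar R$ from its boundary. Let $Y$ be the set of candidates farther than $L'$ from its boundary. Let $F$ be the set of bad probes of $\Lambda$.

By (G1) and Lemma 5(1), the goodness conditions transfer to $G_\Lambda$ with negligible errors. So (G2) and (G5) give (H1) and (H4). Cutting the matrix $(sG_{xy}^2)$ into blocks of side $R$ gives (H2).

*(H5).* Given $f$ on $X$, let $\Phi$ be the function on cells equal to the maximum of $|f|$ there. It is zero on cells that miss $X$. Follow the path in (G4) from a maximizer, stopping if it leaves $X$.

Cauchy–Schwarz along these paths gives $\|\nabla\Phi\|_2^2\le L^{C}\mathcal E^0(f)$, with $C=C(d,a_2,a_3)$. The Sobolev inequality $\|\Phi\|_p\lesssim\|\nabla\Phi\|_2$ on $\mathbb Z^d$ gives (H5). Here we use $d\ge3$.

*(H3).* For a symmetric sub-Markov semigroup, (H5) implies $e^{-t\mathcal L}(x,y)\lesssim(K/t)^{d/2}$ [13]. Hence, entrywise,
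$$\Gamma\le e(\mathcal L+\tau)^{-1}+CK^{d/2}\tau^{1/2}.$$
The last term is below $\delta^3$.

The matrix $(\mathcal L+\tau)^{-1}$ is the Green function of a walk with jump rate at most $1$, killed at rate at least $\tau$. Jumps longer than $R$ have negligible rate. So the walk travels a distance $\bar R/4$ only with negligible probability. Grounding probes only decreases its Green function. Thus (G3) gives (H3).

The same arguments give (H1)–(H5) in the boxes of Rule 2.

*(H6).* We claim that w.o.p. the following holds.

> **(P)** Let $x\in X$, and let $\square\subset\Lambda$ be a cube of side $L'^2$ within distance $2L'^2$ of $x$. Then a path in $B(x,CL'^2)$, with conductances at least $1/L'$, joins $x$ to $Y\cap\square$ or to the ground.

The cube contains at least $L'^d/2$ points of $L'\mathbb Z^d\setminus\{0\}$ that pass the test in Rule 1 and are farther than $2L'$ from the boundary. Use (G4) repeatedly to visit all their cells, stopping if the ground is reached.

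This path does not depend on the new labels. In each of these cells, a visited probe is the candidate with probability at least $r^{-d}$, independently of the other cells. This proves (P).

Each path can be shortened to $O(L'^{2d})$ edges. Cauchy–Schwarz and summation over $x$ give (H6) with $\Upsilon=L'^{5d}$.

### 5.4. Running the flow

Apply Proposition 3 in $\Lambda$, and in the box of Rule 2 for each $y\in Y$. W.o.p. all of $Y$ is retained.

The two flows give the same $m_y(t_1)$ up to a negligible error. To see this, mark the small-box flow by a tilde. For $t\le t_1$, Lemma 5(3) applies with $\Xi\lesssim1/s'$. For $x\in X\cap B(y,L'/8)$, the resolvent identity and (3.3) give
$$|G_{xx}-\tilde G_{xx}|\lesssim\max_{|w-x|\le C\bar R/s'}|m_w-\tilde m_w|+\text{negligible}.$$
Insert this in the equation for $m-\tilde m$ and iterate $L$ times. This is possible because $L\bar R/s'\ll L'$. The remainder $(Ct_1)^L/L!$ is negligible.

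We may therefore replace the parameters on $Y$ by those of Rule 2. This gives a state on $\Lambda$ that agrees with $z^\flat$ on $\frac34\Lambda$. From now on $z^\flat$ denotes this state, and $z^\sharp$ is obtained from it by closing $F$.

We apply Rule 4 only to probes in $\frac12\Lambda$. Information travels at most a distance $\ell$ per round. So the outcome agrees with the true stage $k+1$ on $\frac14\Lambda$.

At the time $u$ with $\sigma(u)=L'^{-1/2}$, Lemma 5(3) makes $G_{xy}(u)$ negligible for $x\in Y$ and $y\in(Y\cup F)\setminus\{x\}$. Also $\nu(u)\le KL'^{-1/6}$. Thus (a) gives
$$|G^\flat_{xy}|\le\epsilon_0\quad(x\ne y\in Y),\qquad\|1_FJ^\flat G^\flat e_x\|^2\le\epsilon_0,\qquad\epsilon_0:=s'^{76}. \tag{5.2}$$

By (d) and Lemma 5(3), the good points of $\frac45\Lambda$ are $L'^{5d+2}$-screened in $z^\flat$. Suppose that at most $s'^{-12}$ probes have been cleaned. By Lemma 5(1), screening persists in both states at points farther than $L'^{5d+2}$ from all bad and cleaned points.

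There are at most $n+s'^{-12}\ll L'$ bad and cleaned points. So every point of $\frac34\Lambda$ is surrounded by a screened shell of radius $\ll\ell$. By Lemma 5(2),
$$\text{every point of }\tfrac34\Lambda\text{ is }\ell\text{-screened in both states.} \tag{5.3}$$

### 5.5. The cleaning stops

We know nothing about the inside of the bad region, so we use only the rank of its effect.

**Lemma 6.** *W.o.p. at most $s'^{-12}$ probes are cleaned, and some round closes no probe.*

**Proof.** Let $J=J^\sharp$ be the current channel map, which omits the channels of $F$. Let $\Pi$ be the orthogonal projection onto
$$\mathcal V=JG^\flat\ell^2(F),\qquad\dim\mathcal V\le n .$$
The matrix $J(G^\sharp-G^\flat)J^*$ is symmetric, has norm at most $2$, and has range in $\mathcal V$. So its column $y$ has norm at most $2\|\Pi e_y\|$.

By (5.3), $\mathfrak d_y$ may be computed in $\Lambda$ with negligible error. Hence each probe closed in a round satisfies, at the start of that round,
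$$\|\Pi e_y\|^2\gtrsim s'^5. \tag{5.4}$$
A round therefore closes $O(ns'^{-5})$ probes. Inductively, the total never exceeds $s'^{-12}$.

Perform the closings one at a time. Closing $w$ adds $u=\sqrt{s'}\zeta_w+s'm_w$ to $z_w$, where $\zeta_w$ is a fresh standard Gaussian. W.o.p. all $|\zeta_w|\le\log L$. The resolvent changes by
$$G^\flat\mapsto G^\flat-\frac{u}{1+uG^\flat_{ww}}\,G^\flat e_we_w^TG^\flat .$$
Let $b_w$ be $JG^\flat e_w$ with its probe coordinate $w$ set to zero. Each vector $\varphi=JG^\flat c$ changes by
$$\varphi\mapsto\varphi+\varphi(w)(\xi_wb_w-e_w),\qquad\xi_w=-\zeta_w/\sqrt{\operatorname{Im}m_w}+O(L^{-c}). \tag{5.5}$$

By these formulas, (5.2) persists up to a factor $2$, and each remaining $b_y$ moves by at most $s'^{63}$ in total. By (2.1) and (5.2), the vectors $b_w$ used in successive closings therefore satisfy
$$\|b_w\|^2=\operatorname{Im}m_w+O(L^{-c}),\qquad|\langle b_w,b_{\tilde w}\rangle|+|b_w(\tilde w)|\lesssim s'^{63}\quad(w\ne\tilde w). \tag{5.6}$$

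Suppose all rounds are nonempty. At the first closing $w$ of a round, let $\varphi=\Pi e_w/\|\Pi e_w\|$. By (5.4), $\varphi(w)\gtrsim s'^{5/2}$. Call the round *successful* if
$$\big|\langle b_w,\varphi\rangle-\varphi(w)\zeta_w\sqrt{\operatorname{Im}m_w}\big|\ge\tfrac12\varphi(w)\sqrt{\operatorname{Im}m_w}.$$
This has conditional probability at least $1/2$. So w.o.p. at least $s'^{-6}/4$ rounds are successful.

Propagate $\varphi$ by (5.5) through this and all later closings. We get a vector in the final space $\mathcal V$, of the form
$$\varphi^{\rm fin}=\varphi+\sum_{\tilde w}c_{\tilde w}(\xi_{\tilde w}b_{\tilde w}-e_{\tilde w}),\qquad c_w=\varphi(w).$$
By (5.6), $c_{\tilde w}=\varphi(\tilde w)+O(s'^{40})$. Hence $\sum|c_{\tilde w}|^2\lesssim1$ and $\|\varphi^{\rm fin}\|\lesssim\log L$. For a successful round, (5.6) also gives $|\langle b_w,\varphi^{\rm fin}\rangle|\gtrsim s'^{5/2}$.

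So each successful round yields $\|\Pi^{\rm fin}b_w\|^2\gtrsim s'^5/\log^2L$. The $b_w$ are almost orthogonal, so $\sum_w\|\Pi^{\rm fin}b_w\|^2\lesssim n$. There are thus $O(ns'^{-5}\log^2L)\ll s'^{-6}$ successful rounds, a contradiction. ∎

Let $Y'$ be the set of surviving probes in $\frac12\Lambda$. By Lemma 6, $\mathfrak d_y\le s'^2$ on $Y'$. We next show that (c) survives: for each $f$ supported on $Y'$ there is $g$ with
$$\mathcal E^0(g)+s'\sum_Y(f-g)^2\lesssim\mathcal E^\sharp(f). \tag{5.7}$$

Let $S$ act as the identity on closed channels. Closing $n_1$ probes changes $S$ by a matrix $\Theta$ of rank at most $3n_1$ and norm at most $2$. Put $\theta=\max_{Y'}\|\Theta e_x\|^2$. Take $g$ from (c). By Hölder's inequality and (H5),
$$\|[\Theta,f]\|_{\rm HS}^2\lesssim\sum_xf_x^2\|\Theta e_x\|^2\lesssim n_1\theta^{1/3}K\,\mathcal E^0(g)+\theta\sum_Y(f-g)^2 .$$

We use this twice.

* For the cleaning of $z^\flat$, we have $n_1\le s'^{-12}$ and $\theta\lesssim s'^{126}$.
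* For the subsequent closing of $F$, we have $n_1\le n$ and $\theta\lesssim s'(s'^4+\epsilon_0)$.

In both cases the right side is $o(1)$ times the form $\mathcal E(f)$ in (c). Now (2.2) gives (5.7).

### 5.6. The point $o$ is good at stage $k+1$

*(G1).* By (5.3), the resolvent identity for a box of radius $\ell$ gains a factor $e^{-L/2}$ and moves the starting point by at most $2\ell$. Since $R'=L'^2\ell$, we can iterate it $L'$ times and finish with (5.1). This gives (G1).

By Lemma 5(1), the other conditions can now be checked with $G^\sharp_\Lambda$. Assume that $o\in Y'$.

*(G2), (G5).* For $x\in Y'$, the cleaning and the closing of $F$ change $JGe_x$ by $O(s'^2)$. So entries on $Y'$ change by $O(s'^{3/2})$. By Schur's test, the matrix $(s'G_{xy}^2)$ changes by $O(s'^2)$ in norm. Now use (5.2), (b), and $\nu(t_1)^{1/5}\le s'^{0.06}\ll\delta'^2$.

*(G3).* As in §5.3, we may use the network on $Y'$. We have $\|P_o\|_{p^*}^2\lesssim s'^{1/3}$ and $\|P_o\|_2^2\lesssim s'^2$. By (5.7) and (H5),
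$$\langle P_o,f\rangle^2\lesssim(Ks'^{1/3}+s')\,\mathcal E^\sharp(f).$$
Hence $\langle P_o,\Gamma P_o\rangle\ll\delta'^3$.

*(G4).* Let $\mathcal C$ be the cluster of $o$ in $B(o,r'^2)$ under edges of conductance at least $2L'^{-a_3}$. Put $\mathcal N(\rho)=|\mathcal C\cap B(o,\rho)|$. If (G4) fails, then $\mathcal C$ misses an adjacent cell, and its probes have background conductance below $2L'^{-a_3}$.

Let $8r'\le\rho\lesssim r'$. Let $f$ be $1_{\mathcal C}$ times a $\rho^{-1}$-Lipschitz cutoff that equals $1$ on $B(o,\rho)$ and vanishes outside $B(o,2\rho)$. By (5.3) and the choice of $a_3$,
$$\mathcal E^\sharp(f)\lesssim(\ell/\rho)^2\mathcal N(3\rho).$$

Tile $B(o,\rho)$ by cubes of side $L'^2$, and mark those that meet $\mathcal C$. At least $L'^{-2d}\mathcal N(\rho/2)$ cubes are marked. A fixed fraction are unmarked, because of the missed cell. By the isoperimetric inequality in a box, there are $\gtrsim L'^{-2d}\mathcal N(\rho/2)/\rho$ adjacent marked–unmarked pairs.

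For each pair, (P) joins a point of $Y$ where $f=1$ to the ground or to a point of $Y$ where $f=0$. So the part of the left side of (5.7) near that pair is $\gtrsim L'^{-2d-1}$. These neighbourhoods have bounded overlap. Therefore
$$\mathcal N(\rho/2)\lesssim L'^{4d+1}\ell^2\rho^{-1}\mathcal N(3\rho)\le r'^{-1/2}\mathcal N(3\rho).$$
Iterating $2d+1$ times gives $1\lesssim r'^{-d-1/2}r'^d$, a contradiction.

This proves the first assertion of Proposition 4.

For the second, take $o=0$. With probability at least $1-L^{-D/2}$ the box $\Lambda$ has no bad point. In that case the origin, if it is a probe, is a candidate and is w.o.p. retained. It is not cleaned, because $z^\sharp=z^\flat$ near it. ∎

## 6. From the induction to the spectrum

Sections 7 and 8 show that at stage $0$ each point is good w.o.p., for all sufficiently small $\eta$. Assume this for now.

By Proposition 4, with probability at least $1-s_0$ the origin is a good probe at every stage. As $k\to\infty$ the states converge pointwise to $V$, and their resolvents are bounded by $1/\eta$. So the resolvents converge strongly to $(H-E-i\eta)^{-1}$. Now (G2) gives (1.1).

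In the rest of this section $G$ is the resolvent of $H$. For nearest neighbours $x,y$, the function $G_{xy}$ is a difference of Herglotz functions and is almost surely not identically zero. By Fubini's theorem, for almost every $E$, almost surely all the limits $G_{xx}(E+i0)$ and $G_{xy}(E+i0)$ are finite and nonzero. Fix such an $E\in I$.

Suppose that $\operatorname{Im}G_{yy}>0$. This property does not depend on $V_y$. Adding $u$ to $V_y$ replaces $G_{xx}$ by
$$G_{xx}-\frac{uG_{xy}^2}{1+uG_{yy}}.$$
As $u$ varies this traces a circle, so it is real for at most two values of $u$. Thus almost surely $\operatorname{Im}G_{xx}>0$ as well.

The event $\{\operatorname{Im}G_{00}(E+i0)>0\}$ is therefore translation invariant up to null sets. It has positive probability by (1.1). By ergodicity it has probability one.

Let $\mathcal Z$ be the set of $E\in I$ at which $-1/G_{00}(E+i0)$ does not exist as a point of $\mathbb C_+$. Almost surely $|\mathcal Z|=0$. The set $\mathcal Z$ does not depend on $V_0$. It carries the singular part in $I$ of the spectral measure $\mu_0$ of $e_0$.

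Spectral averaging [10, 12] gives $\int\mu_0(\mathcal Z)\,dV_0=|\mathcal Z|=0$. So almost surely $\mu_0$ is absolutely continuous on $I$, with almost everywhere positive density. The same holds at every site. This proves Theorems 1 and 2, given the initial estimates.

## 7. The initial estimate for band matrices

### 7.1. Conditions (G1) and (G4), in both models

At stage $0$ every site has absorption $\asymp s_0$. So (G1) holds w.o.p. by the Combes–Thomas estimate [12], which here gives exponential decay on a length at most $L^{d+3}$. By the proof of Lemma 5(1), we may then compute on $\mathbb Z^d$ or on a large torus.

In the band model, binomial tail bounds give the following w.o.p.:
$$\text{each pair with }|u-v|\le W\text{ has}\gtrsim M\text{ sites }w\text{ with }H_{uw}^2,\,H_{wv}^2\ge1/M. \tag{7.1}$$

Let $f$ be the indicator of the strong cluster of $o$ in $B(o,r^2)$. The identity $[H_0,f]=-G^{-1}[G,f]G^{-1}$ shows that $f_u=f_v$ whenever $u,v\in B(o,3r)$ and $|(H_0)_{uv}|\ge1/L$. This gives (G4) for the Anderson model and, with (7.1), for the band model.

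### 7.2. Conditions (G2), (G3) and (G5)

We prove these at $\eta=0$ with room to spare. They then hold for small $\eta$ by continuity.

Work on a torus $\mathbb T$ of side $10\bar R$. Let $\Sigma_{uv}=1/(M-1)$ for $0<|u-v|\le W$, and $\Sigma_{uv}=0$ otherwise. The spectrum of $\Sigma$ lies in $[-\frac12,1]$. For $\sigma=e^{-t}\in[1/M,1]$ set
$$dH_{uv}=\sqrt{\sigma\Sigma_{uv}}\,d\beta_{uv},\qquad H(0)=0,\qquad G=(H(t)-E-\sigma m)^{-1},$$
where $m=m(E)$. Then $G(0)=m$. At $\sigma=1/M$, $G$ has the law of the stage-$0$ resolvent.

We use §2 with $X=\mathbb T$ and $\alpha=\sigma\operatorname{Im}m$, but now put $\Gamma=(\mathcal L+\tau)^{-1}$. Then (2.3) holds with $T+\tau$ in place of $T$. Define $v$, $Q$, $\varepsilon$, $\bar T$ and $a_u$ as in §3. With $\circ$ the entrywise product,
$$dG=-G\,dH\,G+\sigma G\chi G\,dt,\qquad\chi=\operatorname{diag}(\Sigma\varepsilon)+\Sigma\circ G .$$

Let $\mathfrak g=M^{-1/2}+\max|G_{xy}-m\delta_{xy}|$. While $\mathfrak g$ is small, (3.3) holds and $\|\chi\|\lesssim\mathfrak g$. Moreover, for $b=GJ^*h$ or $b=G^*J^*h$,
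$$\sum_u\Sigma_{uw}|G_{xu}|^2\lesssim\mathfrak g^2,\qquad\sum_u\Sigma_{uw}|b_u|^2\lesssim\mathfrak g\|h\|^2 . \tag{7.2}$$
The second bound holds because the Gram matrix $\operatorname{Im}G$, restricted to $B(w,W)$, has norm $O(M\mathfrak g)$.

The entries of $G$ have noise rate $\lesssim\min(v,1/(M\sigma))$. Also
$$dQ=(-Q+Q\Sigma Q+O(\mathfrak g))dt+d\mathcal M, \tag{7.3}$$
with noise rate $O(\mathfrak g^2)$ by the first bound in (7.2). The error term includes one additional Itô term. Its bilinear form is $\sigma^2\sum\Sigma_{uw}(GfG)_{uw}(G\tilde fG)_{uw}$, and its norm is $O(\mathfrak g)$ by the second bound in (7.2).

**Early times.** Without errors, (7.3) is solved by $\bar Q=\sigma m^2(1-(1-\sigma)m^2\Sigma)^{-1}$, which has norm $O(\sigma)$. Gronwall's inequality gives
$$\mathfrak g+\|Q-\bar Q\|\prec\sigma^{-C}M^{-1/2}$$
as long as the right side is small. Choose $c_0>0$ small and put $\delta_*=M^{-c_0}$. Then $\mathfrak g\le\delta_*$ for $\sigma\ge\delta_*$. At $\sigma=\delta_*$ we have $v+\|Q\|\lesssim\delta_*$.

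At $\sigma=1/2$ we have $\|H\|\prec1$ by (M), and $\mathcal E(f)=\frac12\alpha^2\|G[H,f]G\|_{\rm HS}^2$. Applying (7.1) at that time gives $1-\Sigma\prec\mathcal L$.

**Bootstrap.** Put $\bar\Gamma=\bar T^{-1}+\omega(1-\Sigma+\tau)^{-1}$. We propagate the bounds
$$\begin{gathered}\mathfrak g\le\omega^2\delta_*^{1/2};\qquad\Gamma\le(1+\delta_*^{1/5})\bar\Gamma\quad(\sigma\le\tfrac12);\\ v\le\omega\delta_*,\qquad \|Q\|\le\delta_*^{1/5}\quad(\sigma\le\delta_*).\end{gathered} \tag{7.4}$$

Since $1-\hat\Sigma(k)\gtrsim\min(1,W^2|k|^2)$ and $d\ge3$, the entries of $\Sigma^2(1-\Sigma+\tau)^{-1}$ are $O(1/M)$. Hence
$$\langle j,\bar\Gamma j\rangle\le(\bar T^{-1}+C\omega)\|j\|_2^2+C\omega M^{-1}\|j\|_1^2. \tag{7.5}$$
Write $\mathcal E^\tau(f)=\langle f,\Gamma^{-1}f\rangle$. The bound on $\Gamma$ also gives
$$\sigma\sum_{u,w}\Sigma_{uw}\big(\mathcal E_u(f)+(f_u-f_w)^2\big)\lesssim\omega\,\mathcal E^\tau(f). \tag{7.6}$$

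*Drift of the network.* Apply Itô's formula to $\mathcal E(f)=\frac12\alpha^2\|[G,f]\|^2_{\rm HS}$. The factor $\alpha^2$ contributes $-2\mathcal E$. The drift of $G$ contributes
$$O\big(\|\chi\|\mathcal E+\mathcal E^{1/2}\|[\chi,f]\|_{\rm HS}\big)=O(\omega\mathfrak g)\,\mathcal E^\tau,$$
by (7.6) and $\sigma\ge1/M$. The Itô term is
$$\frac\sigma2\sum_{u,w}\Sigma_{uw}\sum_{x,y}(f_x-f_y)^2\Big(|a_u(x)|^2|a_w(y)|^2+\operatorname{Re}\mu_x\bar\mu_y\Big),\qquad\mu=a_u\cdot\bar a_w.$$
Its first part is at least
$$(1-C\mathfrak g)\sum_uT_u\operatorname{Var}_{P_u}f=(1-C\mathfrak g)\big(2\mathcal E-\langle\mathcal Lf,T^{-1}\mathcal Lf\rangle\big).$$

In the second part, with $h=f-f_u$, half the sum over $x,y$ equals
$$\operatorname{Re}\Big(\sum h^2\mu\ \overline{\sum\mu}\Big)-\Big|\sum h\mu\Big|^2 .$$
Here $\sum\mu=\operatorname{Im}G_{uw}=O(\mathfrak g)$. By (7.2) and (7.6), the second part is $O(\omega\mathfrak g)\mathcal E^\tau$.

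So the drift of $\mathcal L$ is at least $-\mathcal L^2/\bar T-C\omega\mathfrak g\,\Gamma^{-1}$. Its contribution to $d\Gamma$ is at most $(\bar T^{-1}+C\omega\mathfrak g\Gamma)dt$.

*Noise of the network.* The coefficient $N_{uw}$ of $dH_{uw}$ in $d\mathcal L$ is given by
$$N_{uw}f=-\operatorname{Im}\big[a_u\cdot S^*((f-f_w)a_w)+a_w\cdot S^*((f-f_u)a_u)+(f_u-f_w)\,a_w\cdot\bar a_u\big].$$
For $u\ne w$ we have $\|a_w\cdot\bar a_u\|^2\lesssim\sigma\mathfrak g^2$. With (7.2), (7.5) and (7.6) this gives
$$\sigma\sum_{u,w}\Sigma_{uw}N_{uw}\Gamma N_{uw}\lesssim\omega^2\mathfrak g^2\,\Gamma^{-1}.$$
This replaces (3.8). The end of Step 2 of §3 now improves the bound on $\Gamma$.

*The bounds on $v$ and $Q$.* Step 3 of §3 applies. Its Itô term is now $\lesssim\sum(\Sigma j)_w|G_{wy}|^2j_y$. We bound this by applying (2.3) and (7.5) to $j+\Sigma j$, which gives $O(\delta_*^{1/5}v_x+\omega/M)$.

The drift and noise estimates are unchanged, because $\Sigma$ is doubly stochastic. So $v\lesssim\delta_*$. Equation (7.3) gives $\|Q\|\prec\delta_*^{2/5}$.

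*The bound on $\mathfrak g$.* After $\sigma=\delta_*$, the martingale part of each entry is $\prec(\omega\delta_*)^{1/2}$. Put
$$\mathfrak g_2=\max_u\Big(\sum_w\Sigma_{uw}|G_{uw}|^2\Big)^{1/2}\ge\|\Sigma\circ G\|.$$
By (7.2), the drift of $G$ has size $O(\mathfrak g^{3/2})$ in this norm. Hence $\mathfrak g_2\prec(\omega\delta_*)^{1/2}$.

Next, $d\varepsilon=(Q\Sigma\varepsilon+O(\mathfrak g_2))dt+d\mathcal M$. By (I), $\|\varepsilon\|_\infty\le\omega\delta_*^{1/2}$. Thus $\|\chi\|\lesssim\omega\delta_*^{1/2}$, and then $\mathfrak g\prec\omega\delta_*^{1/2}$.

So (7.4) holds w.o.p. down to $\sigma=1/M$. There (7.5) gives $\langle P_o,\Gamma P_o\rangle\lesssim\omega\delta_*$. This proves (G2), (G3) and (G5) with $\gamma=c_0/20$, and completes the proof of Theorem 1. ∎

## 8. The initial estimate for the Anderson model

Let $s=\lambda^2$, $0<\eta\le s$ and $\gamma=1/(20d)$. The stage-$0$ resolvent on $\mathbb Z^d$ is deterministic. Its symbol is
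$$\hat G(\theta)=\frac1{\mathsf e(\theta)-\mathsf z},\qquad\mathsf e(\theta)=2\sum_j\cos\theta_j,\qquad\mathsf z=E+i\eta+s\,m(E).$$

The Bessel functions satisfy $|\mathsf J_n(u)|\lesssim\min(1,|u^2-n^2|^{-1/4})$ [14], and are exponentially small in $n$ for $u\le n/2$. Therefore
$$|G_{0x}|\le\int_0^\infty\prod_j|\mathsf J_{x_j}(2t)|\,dt\lesssim(1+|x|)^{-1/2}. \tag{8.1}$$
The same time representation shows that $(\Delta-\mathsf z)^{-1}_{00}$ is $\frac12$-Hölder up to the real axis. Its imaginary part is positive on $(-2d,2d)$, being $\pi$ times a convolution of arcsine densities. Hence $\operatorname{Im}\mathsf z\asymp s$ and $|G_{00}-m(E)|\lesssim s^{1/2}$.

**Condition (G2).** The matrix $(G_{xy}^2)$ has symbol
$$\int\hat G(\theta)\hat G(\theta+k)\,d\theta=-\int_0^\infty\!\!\int_0^\infty e^{i\mathsf z(t+u)}\prod_j\mathsf J_0(2|t+ue^{ik_j}|)\,dt\,du .$$
We have $|t+ue^{ik_j}|\ge\max(|t-u|,(t+u)|\cos(k_j/2)|)$.

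Suppose that $|\cos(k_j/2)|\ge|E|/(4d)$ for some $j$. Then the product is $\lesssim(1+t+u)^{-1/2}(1+|t-u|)^{-1}$. So the symbol is $O(s^{-1/2}\log(1/s))$.

Otherwise $|\mathsf e(\theta)+\mathsf e(\theta+k)|\le|E|$ for all $\theta$, and we use
$$\hat G(\theta)\hat G(\theta+k)=\frac{\hat G(\theta)+\hat G(\theta+k)}{\mathsf e(\theta)+\mathsf e(\theta+k)-2\mathsf z}.$$
Since $E\ne0$, the symbol is $O(\log(1/s))$. This proves (G2).

**A lower bound on the network.** Put $\varphi_k(\theta)=\mathsf e(\theta+k)-\mathsf e(\theta)$. Then
$$\hat{\mathcal L}(k)\ge\frac{\alpha^2}2\int|\hat G(\theta+k)-\hat G(\theta)|^2d\theta\gtrsim\int_{|\mathsf e(\theta)-E|\le s}\frac{\varphi_k^2}{s^2+\varphi_k^2}\,d\theta .$$
The function $\varphi_k$ is a linear combination of the $\cos\theta_j$ and $\sin\theta_j$. Its coefficient vector has norm $\asymp|k|$.

These $2d$ functions are linearly independent on the regular part of $\{\mathsf e=E\}$. Indeed, the reflections $\theta_j\to-\theta_j$ eliminate the sines from any relation. The cosines fill an open piece of an affine hyperplane that misses the origin.

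By the coarea formula and compactness of $I$, the integral of $\varphi_k^2$ over the shell is $\gtrsim s|k|^2$. Since also $|\varphi_k|\lesssim|k|$,
$$\hat{\mathcal L}(k)\gtrsim s\min(1,|k|^2/s^2). \tag{8.2}$$

**Condition (G3).** By (8.1), (8.2) and (2.1), for every $\rho\ge1$,
$$\langle P_0,\Gamma P_0\rangle\lesssim s\sum_x|G_{0x}|^4+s^{d-1}\lesssim s\rho^d+\rho^{-1}.$$
Taking $\rho=s^{-1/(d+1)}$ gives (G3).

**The substitute for (G5).** The entries of $G$ are bounded, by (8.1). Pairs with $|G_{xy}|>\delta$ satisfy $|x-y|\lesssim\delta^{-2}$. By (8.2), $\mathcal E(f)\gtrsim s\|\nabla f\|^2$.

This last bound also holds for $f$ supported on the set $X$ in any of our boxes. The boundary changes $\mathcal E(f)$ by a negligible multiple of $\|f\|^2$, and $\|f\|^2$ is at most a polynomial times $\|\nabla f\|^2$. Hence
$$s^2\sum_{|G_{xy}|>\delta}(f_x-f_y)^2\lesssim s\,\delta^{-2d-4}\mathcal E(f)\ll\delta\,\mathcal E(f),$$
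which is (H4). Together with §7.1, this completes the proof of Theorem 2. ∎

## References

1. P. Bourgade, L. Erdős, H.-T. Yau, J. Yin, *Universality for a class of random band matrices*, arXiv:1602.02312.
2. H.-T. Yau, J. Yin, arXiv:2501.01718; L. Erdős, V. Riabov, arXiv:2506.06441; R. Drogin, arXiv:2508.05802.
3. J. Fan, G. Zou, arXiv:2609.23389; P. Ghosal, G. Remy, arXiv:2611.15085.
4. S. Dubova, F. Yang, H.-T. Yau, J. Yin, *Delocalization of non-mean-field random matrices in dimensions $d\ge3$*, arXiv:2507.20274.
5. A. Black, R. Drogin, F. Hernández, *Self-consistent equations and quantum diffusion for the Anderson model*, arXiv:2506.06468.
6. OpenAI, preprint released 6 October 2026, as described in Appendix B of *Extended states on the Bethe lattice revisited*, arXiv:2610.11611.
7. P. von Soosten, S. Warzel, *Random characteristics for Wigner matrices*, Electron. Commun. Probab. 24 (2019).
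8. M. Büttiker, *Role of quantum coherence in series resistors*, Phys. Rev. B 33 (1986).
9. J. Fröhlich, T. Spencer, Commun. Math. Phys. 88 (1983); H. von Dreifus, A. Klein, Commun. Math. Phys. 124 (1989).
10. B. Simon, T. Wolff, Comm. Pure Appl. Math. 39 (1986); V. Jakšić, Y. Last, Invent. Math. 141 (2000).
11. J. Tropp, Electron. Commun. Probab. 16 (2011); for continuous time, E. Bacry, S. Gaïffas, J.-F. Muzy, Probab. Theory Related Fields 170 (2018).
12. M. Aizenman, S. Warzel, *Random Operators*, American Mathematical Society, 2015.
13. N. Varopoulos, *Hardy–Littlewood theory for semigroups*, J. Funct. Anal. 63 (1985).
14. I. Krasikov, *Approximations for the Bessel and Airy functions with an explicit error term*, LMS J. Comput. Math. 17 (2014).
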